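\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Exp}{\mathbb{E}}

\title{A Short Proof of the Integrality Gap Bound for the\\
Lov\'asz Theta Function in Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Bansal, Gupta and Guruganesh proved that the Lov\'asz
  $\vartheta$-function of a graph of maximum degree $d$ exceeds its
  independence number by a factor of at most
  $\widetilde{O}(d/\log^{3/2} d)$. We give a short, self-contained proof
  of the stronger bound
  \[ O(d/\log^2 d), \]
  which is within a constant factor of the unique-games hardness of the
  problem.

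  The proof uses neither Ramsey theory nor SDP rounding. From an SDP
  solution we define a weighted count $Z(t)$ of all vertex subsets, such
  that $Z(0)$ is the number of independent sets. One sum of squares shows
  that $Z$ is non-increasing, and Jensen's inequality shows that $Z$ is
  still large at $t=\frac14\log d$.
\end{abstract}

\section{Introduction}

The independence number $\alpha(G)$ of a graph $G$ is the largest number
of pairwise non-adjacent vertices in $G$. On general $n$-vertex graphs it
is hard to approximate within $n^{1-\varepsilon}$~\cite{Has99}. The
classical efficiently computable upper bound on it is the
$\vartheta$-function of Lov\'asz~\cite{Lov79}, which is the value of a
semidefinite program (SDP).

Our subject is the integrality gap of this SDP, the largest possible ratio
$\vartheta(G)/\alpha(G)$, on graphs of maximum degree $d$. The greedy
algorithm bounds it by $d+1$. Gaussian rounding, in the style of Karger,
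Motwani and Sudan~\cite{KMS98}, brings it down to
$O(d\log\log d/\log d)$~\cite{AK98,Hal02}. In the other direction,
Austrin, Khot and Safra~\cite{AKS11} showed that estimating $\alpha(G)$
within a small constant times $d/\log^2 d$ is unique-games hard.
Bansal~\cite{Ban15} came within $\mathrm{poly}(\log\log d)$ factors of
this threshold by strengthening the SDP with $\mathrm{polylog}(d)$ levels
of a hierarchy.

For the SDP itself, the main theorem of Bansal, Gupta and
Guruganesh~\cite[Theorem~1.1 and Section~3]{BGG15} is
\begin{equation}
  \label{eq:bgg}
  \frac{\vartheta(G)}{\alpha(G)}
  = O\bigg(d\,\Big(\frac{\log\log d}{\log d}\Big)^{3/2}\bigg).
\end{equation}
We know of no better bound in the literature, and of no essentially
different proof. Their argument splits the vertices into three classes by
SDP value. The small values are discarded, and the large ones are handled
by Halperin's rounding theorem~\cite{Hal02}. The remaining vertices span
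no large clique, and for them a Ramsey-type theorem is proved. That
theorem combines the Erd\H{o}s--Szekeres bound, a sampling argument that
counts independent sets, an entropy lemma of Alon~\cite{Alo96}, and
Shearer's analysis of a random independent set in a
neighborhood~\cite{She95}.

\subsection{Our Results}

We replace these steps by a single argument that treats all vertices
alike, and that gives more. Logarithms are natural throughout.

\begin{theorem}
  \label{th:gap}
  If $G$ has maximum degree at most $d$, where $d\ge2$, then
  \[
    \frac{\vartheta(G)}{\alpha(G)}
    \;\le\; 43\,\frac{d\,(1+\log(d+1))}{\log^3 d}
    \;=\; O\Big(\frac{d}{\log^2 d}\Big).
  \]
\end{theorem}

This implies~\eqref{eq:bgg}. Since $\vartheta$ can be approximated to any
fixed accuracy in polynomial time, \cite{AKS11} shows that the order
$d/\log^2 d$ is optimal, assuming the Unique Games Conjecture and
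$\mathrm{NP}\not\subseteq\mathrm{BPP}$.

We obtain a large independent set by showing that there are many
independent sets. Let $\I(G)$ be their number, the empty set included.

\begin{theorem}
  \label{th:count}
  If $G$ has maximum degree at most $d$, where $d\ge2$, then
  \[ \log \I(G) \;\ge\; \frac{3}{128}\cdot\frac{\log^3 d}{d}\cdot\vartheta(G). \]
\end{theorem}

The idea is to count \emph{all} vertex subsets, with a penalty for each
edge and each vertex they contain. Initially edges are forbidden and
vertices are free. We then lower the edge penalties while raising the
vertex penalty. The SDP vectors supply rates at which this exchange can
never increase the count (Lemma~\ref{lem:mono}). Once the edge penalties
are mild, a set of independently sampled vertices shows that the count is
large.

Section~\ref{sec:gap} contains the whole proof and invokes no outside
result about graphs or SDPs. Like the proof in~\cite{BGG15}, it does not
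yield an efficient rounding algorithm. We bypass the Ramsey-type theorem
of that paper rather than reprove it, and we do not address its separate
results on hierarchies.

\section{Preliminaries}
\label{sec:prelim}

Let $G=(V,E)$ have $n\ge1$ vertices. Sums over $ij\in E$ count each edge
once, and $S+i$ stands for $S\cup\{i\}$. Repeatedly choosing a vertex and
removing it together with its neighbors shows that $\alpha(G)\ge n/(d+1)$.

\medskip\noindent{\bf The SDP Relaxation.}
We use the same formulation as~\cite{BGG15}: $\vartheta(G)$ is the maximum
of $\sum_{i\in V}x_i$ over all unit vectors $v_0$ and vectors
$(v_i)_{i\in V}$ such that
\begin{equation}
  \label{eq:sdp}
  x_i = v_0\cdot v_i = \|v_i\|^2 \quad (i\in V), \qquad\qquad
  v_i\cdot v_j = 0 \quad (ij\in E).
\end{equation}
Cauchy--Schwarz gives $0\le x_i\le1$. As is usual in rounding
arguments~\cite{Hal02}, we project away from $v_0$. For $x_i>0$ put
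$y_i=(v_i-x_iv_0)/\sqrt{x_i}$. Expanding the inner products
with~\eqref{eq:sdp} gives
\begin{equation}
  \label{eq:y}
  \|y_i\|^2 = 1-x_i \le 1, \qquad\qquad
  y_i\cdot y_j = -\sqrt{x_ix_j} \quad (ij\in E).
\end{equation}

\medskip\noindent{\bf Bounds for Clique-Free Graphs.}
This paragraph and the next are background only. Vertices with $x_i>1/r$
span no $K_r$, and \cite{BGG15} show that $K_r$-free graphs have
$\alpha(G)=\Omega\big(\frac nd\sqrt{\log d/\log r}\big)$. That bound was
later extended to colorings~\cite{BKNP22,DKPS20}, again through
Ramsey-type counting in neighborhoods. Recently OpenAI~\cite{OAI26} proved
$\alpha(G)=\Omega_r(n\log d/d)$, and Kang refined this to
$\Omega(n\log d/(rd))$; see~\cite{DDM26}. The refined bound is no better
than the greedy one at $r\approx\log d$, which is the critical range for
the integrality gap. It was observed in~\cite{BGG15} that a bound of
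$\Omega(n\log d/(d\log r))$ would give a gap of
$\widetilde{O}(d/\log^2 d)$. We avoid that question by using the vectors
themselves, and not just the absence of cliques.

\medskip\noindent{\bf Soft-Core Models.}
Our weighted count is the partition function of a soft-core repulsive
lattice gas; see Scott and Sokal~\cite{SS05}. Bounding it from below by
Jensen's inequality is the standard mean-field estimate, and a similar
entropy-minus-edges expression serves as the potential in~\cite{OAI26}.
Identity~\eqref{eq:off} below is a finite version of a second-moment
calculation behind the Bochner-type identities of Kondratiev and
Lytvynov~\cite{KL05} and Boudou, Caputo, Dai Pra and Posta~\cite{BCDP06}.
Those identities are used to bound spectral gaps of Glauber dynamics; see
\cite{GJM26} for recent developments. Finally, pairing SDP vectors with a
positive semidefinite matrix that vanishes on non-edges is the familiar
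duality step behind Hoffman-type bounds~\cite{Lov79}. What we believe to
be new is the monotonicity in Lemma~\ref{lem:mono} and its use to bound
the integrality gap.

\section{Integrality Gap}
\label{sec:gap}

We begin with a standard estimate, which reduces Theorem~\ref{th:gap} to
Theorem~\ref{th:count}.

\begin{fact}
  \label{fact:count}
  If $G$ has maximum degree at most $d$, then
  $\log\I(G)\le(1+\log(d+1))\,\alpha(G)$.
\end{fact}
\begin{proof}
  Every independent set has at most $\alpha=\alpha(G)$ vertices, so
  \[
    \frac{\I(G)}{(d+1)^{\alpha}}
    \le \sum_{S\subseteq V}\frac1{(d+1)^{|S|}}
    = \Big(1+\frac1{d+1}\Big)^{n}
    \le e^{n/(d+1)} \le e^{\alpha}. \qedhere
  \]
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}
  \label{lem:mono}
  Let $(y_i)_{i\in V}$ be vectors of length at most $1$ such that
  $a_{ij}:=-y_i\cdot y_j>0$ for every $ij\in E$. For $t\ge0$ define
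  \[
    q_{ij}=1-e^{-ta_{ij}}\quad(ij\in E),\qquad
    w(S)=e^{-t|S|}\prod_{ij\in E:\ i,j\in S}q_{ij},\qquad
    Z(t)=\sum_{S\subseteq V}w(S).
  \]
  Then $Z(t)\le\I(G)$ for all $t\ge0$.
\end{lemma}
\begin{proof}
  At $t=0$ every edge has $q_{ij}=0$, so $Z(0)=\I(G)$. As $Z$ is
  continuous, it is enough to show that $Z'(t)\le0$ for $t>0$. Fix such a
  $t$. All weights are then positive, and we let $S$ be a random set with
  distribution $w(\cdot)/Z(t)$. Since
  $\frac{\partial}{\partial t}\log q_{ij}=a_{ij}(1-q_{ij})/q_{ij}$, we have
  \begin{equation}
    \label{eq:deriv}
    \frac{Z'(t)}{Z(t)}
    = -\Exp|S| + \sum_{ij\in E}a_{ij}\,\frac{1-q_{ij}}{q_{ij}}\,\Pr[i,j\in S].
  \end{equation}
  We compare this with the second moments of the random variables
  \[
    X_i=\begin{cases}
      1 & \text{if } i\in S,\\
      -\,w(S+i)/w(S) & \text{if } i\notin S.
    \end{cases}
  \]
  Adding a vertex to a set never increases its weight, so
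  \begin{equation}
    \label{eq:diag}
    \Exp[X_i^2]
    = \Pr[i\in S]+\sum_{T\not\ni i}\frac{w(T+i)}{Z(t)}\cdot\frac{w(T+i)}{w(T)}
    \le 2\Pr[i\in S].
  \end{equation}

  Now let $i\ne j$. Put $q=q_{ij}$ if $ij\in E$, and $q=1$ otherwise. For
  a set $T$ containing neither $i$ nor $j$, write $b=w(T+i)/w(T)$ and
  $c=w(T+j)/w(T)$. The four sets that agree with $T$ outside $\{i,j\}$
  behave as follows.
  \[
    \begin{array}{c|cccc}
      S         & T  & T+i & T+j & T+i+j\\ \hline
      w(S)/w(T) & 1  & b   & c   & bcq\\
      X_i       & -b & 1   & -bq & 1\\
      X_j       & -c & -cq & 1   & 1
    \end{array}
  \]
  The sum of $w(S)X_iX_j$ over these four sets is
  $w(T)\,bc\,(1-q)=\frac{1-q}{q}\,w(T+i+j)$. Summing over $T$ gives
  \begin{equation}
    \label{eq:off}
    \Exp[X_iX_j]=\frac{1-q}{q}\,\Pr[i,j\in S].
  \end{equation}
  This is zero when $ij\notin E$, so the inner products $y_i\cdot y_j$ on
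  non-edges drop out of the following square. By~\eqref{eq:diag},
  \eqref{eq:off} and then~\eqref{eq:deriv},
  \[
    0\le\frac12\,\Exp\Big\|\sum_{i\in V}X_i\,y_i\Big\|^2
    \le \Exp|S|-\sum_{ij\in E}a_{ij}\,\frac{1-q_{ij}}{q_{ij}}\,\Pr[i,j\in S]
    = -\frac{Z'(t)}{Z(t)}. \qedhere
  \]
\end{proof}

It remains to bound $Z(t)$ from below.

\begin{proof}[Proof of Theorem~\ref{th:count}]
  Take an optimal solution of~\eqref{eq:sdp}, with value
  $\vartheta=\sum_ix_i$. Delete the vertices with $x_i=0$. This preserves
  $\sum_ix_i$ and increases neither the degrees nor $\I(G)$.
  By~\eqref{eq:y}, Lemma~\ref{lem:mono} applies with
  $a_{ij}=\sqrt{x_ix_j}$. Set
  \[ t=\tfrac14\log d, \qquad p=t^2/d. \]
  Since $2\log t\le t$, we have $\log(1/p)=4t-2\log t\ge3t$. In particular
  $p<1$.

  Let $R$ contain each vertex $i$ independently with probability $px_i$.
  For every set $S$ we have $\Pr[R=S]\le p^{|S|}$, and hence
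  $Z(t)\ge\Exp\big[p^{-|R|}w(R)\big]$. Lemma~\ref{lem:mono} and Jensen's
  inequality give
  \begin{equation}
    \label{eq:jensen}
    \log\I(G)\;\ge\;\Exp\log\big(p^{-|R|}w(R)\big)
    \;=\;p\vartheta\Big(\log\frac1p-t\Big)
       -p^2\sum_{ij\in E}x_ix_j\log\frac1{q_{ij}}.
  \end{equation}
  For each edge,
  \[
    \log\frac1{q_{ij}}\le\frac1{q_{ij}}-1=\frac1{e^{ta_{ij}}-1}
    \le\frac1{t\sqrt{x_ix_j}}.
  \]
  The last sum in~\eqref{eq:jensen} is therefore at most
  \[
    \frac1t\sum_{ij\in E}\sqrt{x_ix_j}
    \le\frac1t\sum_{ij\in E}\frac{x_i+x_j}2\le\frac{d\vartheta}{2t}.
  \]
  Using $\log(1/p)\ge3t$ and $pd=t^2$, we conclude that
  \[
    \log\I(G)\;\ge\;p\vartheta\Big(3t-t-\frac t2\Big)
    =\frac{3t^3}{2d}\,\vartheta
    =\frac3{128}\cdot\frac{\log^3d}{d}\cdot\vartheta. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
  Theorem~\ref{th:count} and Fact~\ref{fact:count} give
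  \[
    \frac3{128}\cdot\frac{\log^3d}{d}\cdot\vartheta(G)
    \;\le\;\log\I(G)\;\le\;(1+\log(d+1))\,\alpha(G),
  \]
  and $128/3<43$.
\end{proof}

\end{document}
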